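\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\title{Smoothing and fattening of polyhedra \\ under the mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{main}{Main Theorem}

\begin{document}
\maketitle

\begin{abstract}
We prove that the outer and inner mean curvature flows of the boundary of any compact polyhedron in
$\RR^{n+1}$, $n \leq 6$, are smooth for a short time, and are modelled at each point on the outermost
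self-similar expanding solutions of the tangent cone. The evolution is unique if and only if no tangent cone
fattens. This extends to non-isolated singularities the theorem of Chodosh, Daniels-Holgate and Schulze on
isolated conical points. In $\RR^3$ the faces and edges may be curved, but in $\RR^4$ this is no longer true.
We also give an embedded polyhedral two-sphere with two different smooth evolutions.
\end{abstract}

\section{Introduction}
One of the basic features of the mean curvature flow is that it smooths out many rough initial hypersurfaces
at once. Ecker and Huisken \cite{EH1}, \cite{EH2} proved this for hypersurfaces which are locally Lipschitz
graphs, Lauer \cite{La} for Jordan curves in the plane, and Hershkovits \cite{H} for Reifenberg flat sets.

Perhaps the most familiar singular hypersurfaces, the boundaries of polyhedra, are not covered by these
theorems. Even an embedded polyhedral surface in $\RR^3$ need not be a graph in any direction near a vertex.
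\begin{definition}
A polyhedron in $\RR^{n+1}$ is a finite union of closed convex polyhedra, each with nonempty interior. It is a
polyhedral cone if it is invariant under dilations. A compact set $\Omega$ is a curved polyhedron if for each
$p \in \del\Omega$ there are a polyhedral cone $\calC_p$, a number $\alpha \in (0,1]$ and a Lipschitz map $\Phi$,
defined near $0$, such that
\[
\Phi(0) = p, \qquad |D\Phi(x) - I| \leq C|x|^\alpha \quad \mbox{almost everywhere},
\]
and $\Phi(\calC_p) = \Omega$ near $p$. We call $\calC_p$ the tangent cone at $p$.
\end{definition}
We do not assume that $\del\Omega$ is a manifold. A polyhedron is equal to $p + \calC_p$ near $p$. The image of a
compact polyhedron under a bi-Lipschitz homeomorphism of $\RR^{n+1}$ which is $C^{1,\alpha}$ on each simplex of a
locally finite triangulation is a curved polyhedron.

The evolution of such a set is described by the level set flow $X \mapsto F_t(X)$ of Evans and Spruck \cite{ES} and
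Chen, Giga and Goto \cite{CGG}, which contains every solution, smooth or weak, starting from the closed set $X$.
Write $X^*$ for the closure of the complement of $X$. The outer and inner flows of $M = \del\Omega$ are
\[
M_t^+ = \del F_t(\Omega), \qquad M_t^- = \del F_t(\Omega^*),
\]
and $M$ is said to fatten if $F_t(M) = F_t(\Omega) \cap F_t(\Omega^*)$ acquires interior points. One would like to
know whether $M_t^\pm$ are smooth for a short time, and whether fattening can be read off from the tangent cones.

For an isolated singularity modelled on a cone with smooth link, the first question is Ilmanen's conjecture on the
resolution of point singularities \cite[Problem 16]{I3}. Both questions were answered in that case, for
$n \leq 6$, by Chodosh, Daniels-Holgate and Schulze \cite{CDS}. Very recently J.~Chen \cite{Ch} has constructed flows
out of such a point with any prescribed connected expander as model, assuming a power rate of convergence to the cone.
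These papers depend on the smooth asymptotics of an expander at infinity. For a polyhedron those are not available:
the singular set has dimension $n-1$, the links are themselves singular, and the nonuniqueness of the flow can occur
along every stratum. To our knowledge both questions have remained open for polyhedra, even in $\RR^3$. We answer them here.

\begin{main}
Let $\Omega$ be either a compact polyhedron in $\RR^{n+1}$, $1 \leq n \leq 6$, or a curved polyhedron in $\RR^3$, and let
$M = \del\Omega$. There are $C, T > 0$ such that the following hold.
\begin{itemize}
\item[i)] For $0 < t \leq T$ the sets $F_t(\Omega)$ and $F_t(\Omega^*)$ are smooth domains. Their boundaries $M_t^\pm$ are smooth
compact embedded solutions of the mean curvature flow, satisfy $|A| \leq C/\sqrt t$, and converge to $M$ in Hausdorff distance
as $t \to 0$.
\item[ii)] For every $p \in M$, the domains $t^{-1/2}(F_t(\Omega) - p)$ and $t^{-1/2}(F_t(\Omega^*) - p)$ converge smoothly
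on compact sets to $F_1(\calC_p)$ and $F_1(\calC_p^*)$ as $t \to 0$.
\item[iii)] If none of the cones $\del\calC_p$ fattens, then $F_t(M) = M_t^+ = M_t^-$ for $0 < t \leq T$. Otherwise $F_t(M)$ has
interior points for all these $t$.
\end{itemize}
The second alternative in iii) occurs for an embedded polyhedral two-sphere in $\RR^3$. Finally, if $3 \leq n \leq 6$, then i)
is false for some curved polyhedra in $\RR^{n+1}$.
\end{main}

When the faces are flat, the error in ii) is $O(e^{-c/t})$. The restriction $n \leq 6$ comes, as in \cite{CDS}, from the regularity
theory of stable minimal hypersurfaces, and we make no claim in higher dimensions.

Expanders are the minimal hypersurfaces of the complete, negatively curved metric
\[
g = e^{|x|^2/2n}\,|dx|^2.
\]
We use this to obtain the models by induction on the dimension, starting from the geodesics of $g$ in the plane. It also
explains why curved faces are allowed in $\RR^3$ only. There the model transverse to an edge consists of geodesics, and these depend
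continuously on their endpoints at infinity. One dimension higher, the outermost minimal surface can jump as the cone
varies along an edge. To pass from the models to the actual flow we prove that the level set flow is local up to exponentially
small errors, provided it can be approximated from outside by flows with $|A| \leq C/\sqrt t$. This step uses neither stability nor asymptotic
expansions, so it can be repeated on each stratum.

Several ingredients come from earlier work. The approximation of the level set flow of a cone by stable $g$-minimal hypersurfaces is
due to Ilmanen \cite[Lecture 2]{I2}, who sketched in this way the smoothness of its boundary for cones in $\RR^3$; what we must add is
uniform control at infinity. The squared distance is used as a test function as in Ambrosio and Soner \cite{AS}, and our locality
statement is related to the pseudolocality theorems of \cite{CY} and \cite{INS}, which concern nearly flat initial data. Barriers derived from the stability
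of an outermost expander appear in \cite{CDS}, and power weights in \cite{Ch}. Flows out of singularities have been built from expanders
for planar networks in \cite{INS}, and for the Ricci flow of spaces with edges in \cite{Lv}.

The locality theorem is proved in the next section. In \S 3 we study polyhedral cones and deduce the main theorem for flat
faces; curved faces are treated in \S 4, and the two examples are in \S 5.

\section{Locality of the level set flow}
Let $N_sX$ denote the closed $s$-neighbourhood of $X$. A weak set flow is a closed subset of spacetime which avoids compact smooth
solutions; equivalently, its indicator function is a viscosity subsolution of the level set equation. This is a local condition, and it is preserved
by finite unions. We use the following standard facts, for which see \cite{ES}, \cite{CGG}, \cite{I1}, \cite{AS} and \cite{HW}.
\begin{itemize}
\item[(a)] $F_t(X)$ is the largest weak set flow starting in $X$. It is a semigroup, is monotone in $X$, and commutes with rigid motions,
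parabolic dilations and products with $\RR$. The distance between two such flows does not decrease. Also
$F_t(X) \subset N_{\sqrt{2nt}}X$, and $F_t(X)$ contains all points at distance more than $\sqrt{2nt}$ from $X^*$.
\item[(b)] If $u_X$ solves the level set equation with initial value $\dist(\cdot,X)$, then $\{u_X(\cdot,t) \leq s\} = F_t(N_sX)$ for $s \geq 0$.
If $X_j \to X$ in the local Hausdorff sense, then $u_{X_j} \to u_X$ locally uniformly. In particular
$\limsup F_{t_j}(X_j) \subset F_t(X)$ when $t_j \to t$.
\item[(c)] If $X \cup Y = \RR^{n+1}$, then $F_t(X) \cup F_t(Y) = \RR^{n+1}$ and $F_t(X \cap Y) = F_t(X) \cap F_t(Y)$.
\item[(d)] Suppose that the restriction of a smooth function $f$ to the part $t \leq t_1$ of a weak set flow has a local maximum at $(x_1,t_1)$, where $t_1$
is later than the initial time. Then $\del_t f \geq \tr_\Pi D^2 f$ at this point for some hyperplane $\Pi$.
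\end{itemize}
There is a weak form of locality which follows at once:
\begin{itemize}
\item[(e)] For each $\delta > 0$ there is an $R$ such that if $x \in F_t(X)$ and $X \cap B_{R\sqrt t}(x) \subset Y$, then $x \in F_t(N_{\delta\sqrt t}Y)$.
\end{itemize}
Indeed, we may take $x = 0$ and $t = 1$. A sequence of counterexamples with $R \to \infty$ would subconverge to nonempty sets $X \subset Y$ with
$u_X(0,1) = 0$ and $u_Y(0,1) \geq \delta$, which is absurd.

A smooth closed domain $E$ is {\it $r$-regular} if it has interior and exterior tangent balls of radius $r$ at each boundary point; we allow
$\emptyset$ and $\RR^{n+1}$. Let $d_E$ be its signed distance function, negative inside. A closed set $X$ is {\it $s$-close} to $E$ in an open set $U$ if
\[
d_E \leq s \ \mbox{ on } X \cap U, \qquad d_E \geq -s \ \mbox{ on } X^* \cap U.
\]
Here $s$ may be a function. A family $X_t$ {\it agrees with $E_t$ to exponential order at $p$} if, for some $a > 0$ and all small $t$, it is
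$\sqrt t\, e^{-a/t}$-close to $E_t$ in a fixed neighbourhood of $p$.

A smooth family of domains $E_t$ is a {\it $\Lambda$-regular family}, $\Lambda \geq 1$, if each $E_t$ is $(\sqrt t/\Lambda)$-regular. Let $\nu$ be the outer normal,
$V$ the velocity in this direction, $H = \operatorname{div}\nu$, and
\[
Q = V + H.
\]
If $Q = 0$ we speak of a {\it regular flow}. By the interior estimates of \cite{EH2}, a regular flow satisfies $|\nabla^kA| \leq C_k t^{-(k+1)/2}$ away from its
initial time, and also up to that time if the initial hypersurface does. Hence limits of $\Lambda$-regular flows are $\Lambda$-regular flows, and the convergence is smooth.
By interpolation, two such flows which are $\e\sqrt t$-close are also close in $C^k$ at the scale $\sqrt t$, with error $O(\e^{1/2})$.

\begin{lemma}\label{le:comp}
Let $E_t$, $0 < t_0 \leq t \leq T$, be a $\Lambda$-regular family and $Z_t = F_{t-t_0}(Z_{t_0})$. There are constants $b,\kappa > 0$, depending only on $n$ and $\Lambda$, such that:
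\begin{itemize}
\item[i)] If $Q \geq 0$ in $B_{2\rho}(p)$, $0 < a \leq \rho^2/192$, and $d_{E_{t_0}} \leq \sqrt{t_0}\,e^{-a/t_0}$ on $Z_{t_0} \cap B_\rho(p)$, then
\[
d_{E_t} \leq \sqrt t\, e^{-a/2t} \quad \mbox{on } Z_t \cap B_{\rho/2}(p), \qquad t_0 \leq t \leq \min(T,\kappa a).
\]
\item[ii)] If $Q \geq 0$ everywhere and $d_{E_{t_0}} \leq s\sqrt{t_0}$ on $Z_{t_0}$, $s \geq 0$, then $d_{E_t} \leq s(t/t_0)^b\sqrt t$ on $Z_t$ whenever $s(t/t_0)^b < 1/4\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $s_0 = 1/4\Lambda$. Choose a nondecreasing function $h$, smooth on $(0,\infty)$, which vanishes for $s \leq 0$, equals $s^2$ on $[0,s_0]$, is constant for $s \geq 2s_0$,
and satisfies $h(s) \leq s^2$. Let $d = d_{E_t}$ and $q = h(d/\sqrt t)$, so $q \leq 1$. For a hyperplane $\Pi$ write $\Box = \del_t - \tr_\Pi D^2$, and let $\nabla_\Pi$ be the
component of the gradient in $\Pi$. We claim that for every $\Pi$,
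\begin{equation}
\Box q \leq \frac{Cq}{t} - \frac{|\nabla_\Pi q|^2}{4q} \qquad \mbox{where } q > 0,
\label{eq:q}
\end{equation}
in $B_\rho(p)$ (for $t \leq \rho^2$) in the first case and everywhere in the second, with $C = C(n,\Lambda)$.

If $0 < d \leq 2s_0\sqrt t$ and $k_i$ are the principal curvatures at the nearest point of $\del E_t$, then
\[
\del_t d - \Delta d = -Q + \sum \frac{k_i^2 d}{1 + k_i d} \leq \frac{2n\Lambda^2 d}{t}, \qquad \|D^2 d\| \leq \frac{2\Lambda}{\sqrt t}.
\]
Let $\xi$ be the unit normal of $\Pi$ and $\theta = |\nabla_\Pi d|$. Since $D^2d(\nabla d,\cdot) = 0$, we have $|D^2d(\xi,\xi)| \leq 2\Lambda\theta^2/\sqrt t$. Where $d \leq s_0\sqrt t$, therefore,
\[
\Box q = -\frac qt + \frac{2d}{t}\left(\del_t d - \Delta d + D^2d(\xi,\xi)\right) - \frac{2\theta^2}{t} \leq \frac{Cq}{t} - \frac{\theta^2}{t},
\]
and this is (\ref{eq:q}) because $|\nabla_\Pi q|^2 = 4q\theta^2/t$. Where $d \geq s_0 \sqrt t$ we have $q \geq s_0^2$, while $\Box q$ and $|\nabla q|^2$ are at most $C/t$. The claim follows.
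Hence for any smooth $\phi$, the function $f = qe^\phi$ satisfies
\begin{equation}
\Box f \leq f\left(\frac Ct + \del_t\phi + n\|D^2\phi\| + 3|\nabla\phi|^2\right) \qquad \mbox{where } f > 0.
\label{eq:f}
\end{equation}

For i), take
\[
\phi = \frac{c\zeta^2}{t} - b, \qquad \zeta = \frac{\rho^2 - |x-p|^2}{2\rho}, \qquad c = \frac{8a}{\rho^2} \leq \frac1{24}, \qquad b = 2(C+n)+1.
\]
In $B_\rho(p)$ we have $\del_t\phi = -(\phi+b)/t$, $3|\nabla\phi|^2 \leq (\phi+b)/2t$ and $\|D^2\phi\| \leq 1/t$. So the right side of (\ref{eq:f}) is negative wherever $f > 1$, since $\phi > 0$ there.
On $\del B_\rho(p)$ we have $f < 1$, and the same is true on $Z_{t_0} \cap B_\rho(p)$ because $c\zeta^2 \leq 2a$. By (d), $f \leq 1$ on $Z_t \cap B_\rho(p)$. In $B_{\rho/2}(p)$ we have
$c\zeta^2 \geq 9a/8$, so on this part of $Z_t$, $q \leq e^{b - 9a/8t} \leq e^{-a/t} < s_0^2$ if $t \leq \kappa a$ and $\kappa$ is small. This proves i).

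For ii), take $\phi = -(C+1)\log t - \e\sqrt{1+|x|^2}$. For small $\e$ the right side of (\ref{eq:f}) is negative, and $f \to 0$ at spatial infinity, so a positive maximum of $f$ on $Z$
occurs at time $t_0$. Letting $\e \to 0$ gives $q \leq s^2(t/t_0)^{C+1}$ on $Z_t$.
\end{proof}

The point of i) is that the constants do not depend on $t_0$. We often apply it both to a set and to the closure of its complement; by (c), this gives closeness in the
two-sided sense above. The case $s = 0$ of ii) shows that a regular flow is the level set flow of any of its time slices.

\begin{lemma}\label{le:pers}
For each $\Lambda$ there are $\e > 0$ and $\Lambda'$ with the following property. Let $G_{t_0}$ be $(\sqrt{t_0}/\Lambda)$-regular and $G_t = F_{t-t_0}(G_{t_0})$. Suppose that for each
$t \in [t_0,T]$, and in each ball of radius $4\sqrt t$, the set $G_t$ is $\e\sqrt t$-close to some $(\sqrt t/\Lambda)$-regular domain. Then $G_t$ is a $\Lambda'$-regular flow on $[t_0,T]$.
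\end{lemma}
\begin{proof}
By the short-time existence theorem and interior estimates of \cite{EH2}, there are $\sigma, c, C$, depending only on $n$, such that an $r$-regular domain evolves smoothly for a time $\sigma r^2$,
remains $cr$-regular, and satisfies $|\nabla A| \leq C/r^2$ at the end of this time. This evolution is its level set flow. Suppose that $G_{t_k}$ is $r$-regular with $r = \sqrt{t_k}/2\Lambda$, and that
$t_{k+1} = t_k + \sigma r^2 \leq T$. It suffices to show that $G_{t_{k+1}}$ is $(\sqrt{t_{k+1}}/2\Lambda)$-regular if $\e$ is small.

If not, take counterexamples with $\e \to 0$, normalized so that $t_{k+1} = 1$ and the ball condition fails at the origin. A subsequence converges locally in $C^2$. In $B_4$ the limit is also a limit of
$(1/\Lambda)$-regular domains, so it has tangent balls of radius $1/\Lambda$ on both sides at the origin. By $C^2$ convergence, the approximating domains eventually have tangent balls of radius $1/2\Lambda$
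there, a contradiction.
\end{proof}

We now single out the sets which can serve as local models.
\begin{definition}
A closed set $X$ is tame if there are $\delta, \Lambda, T > 0$ and, for each small $\tau > 0$, a $\Lambda$-regular flow $E^\tau_t$, $\tau \leq t \leq T$, with
\[
F_\tau(N_{\delta\sqrt\tau}X) \subset E^\tau_\tau \subset N_{\Lambda\sqrt\tau}X.
\]
\end{definition}
In this case $F_t(X) \subset E^\tau_t \subset F_{t-\tau}(N_{\Lambda\sqrt\tau}X)$. By (b), $E^\tau_t \to F_t(X)$ as $\tau \to 0$, so $F_t(X)$ is a regular flow on $(0,T]$.

\begin{proposition}\label{pr:loc}
If $X$ is tame and the closed set $Y$ coincides with $X$ near $p$, then $F_t(Y)$ agrees with $F_t(X)$ to exponential order at $p$.
\end{proposition}
\begin{proof}
Suppose that $X = Y$ in $B_{2\rho}(p)$, and put $a = \rho^2/192$, $s(t) = \sqrt t\,e^{-a/2t}$ and $E_t = F_t(X)$. For small $\tau$, (e) gives
\[
F_\tau(Y) \cap B_\rho(p) \subset F_\tau(N_{\delta\sqrt\tau}X) \subset E^\tau_\tau.
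\]
Apply Lemma \ref{le:comp} i) to $E^\tau_t$ and let $\tau \to 0$. We find that $d_{E_t} \leq s(t)$ on $F_t(Y) \cap B_{\rho/2}(p)$ for $t \leq \min(T,\kappa a)$.

For the other inequality, let $S_\tau = E_\tau \cap \overline{B_\rho(p)}$. Then $S_\tau^* \cap B_\rho(p) \subset E_\tau^*$, so we may apply the same lemma to the flow $E_t^*$ and the set $S_\tau^*$.
It shows that a point $x \in B_{\rho/2}(p)$ with $d_{E_t}(x) < -s(t)$ does not lie in $F_{t-\tau}(S_\tau^*)$. By (c) it lies in $F_{t-\tau}(S_\tau)$. Since $S_\tau \subset N_{\sqrt{2n\tau}}Y$ for small $\tau$, (b) gives $x \in F_t(Y)$.
\end{proof}

\begin{proposition}\label{pr:glue}
Let $Y$ be a closed set with compact boundary which coincides near each boundary point with a tame set. Then $F_t(Y)$ is a regular flow on some interval $(0,T]$.
\end{proposition}
\begin{proof}
By Proposition \ref{pr:loc} and (a), we can cover $\RR^{n+1}$ by finitely many open sets $U_i$, all but one of them balls, such that for small $t$ the set $F_t(Y)$ is $\sqrt t\,e^{-a/t}$-close in $U_i$ to a
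$\Lambda$-regular flow $E^i_t$. Choose $\rho$ so that every ball of radius $2\rho$ lies in some $U_i$, and a partition of unity $\chi_i$ whose supports have positive distance from the complements of the $U_i$.
Let $\psi$ be a smooth, odd, nondecreasing function which is the identity near $0$ and constant on $[1/2\Lambda,\infty)$. Set
\[
G^\tau_\tau = \Big\{\sum \chi_i\, \psi(d_{E^i_\tau}/\sqrt\tau) \leq 0\Big\}, \qquad G^\tau_t = F_{t-\tau}(G^\tau_\tau).
\]
At a fixed distance inside $U_i \cap U_j$, the two functions being averaged differ by an exponentially small amount, together with their derivatives. Thus for small $\tau$ the domain $G^\tau_\tau$ is
$(\sqrt\tau/2\Lambda)$-regular. After decreasing $a$, it is also $\sqrt\tau\,e^{-a/\tau}$-close to $E^j_\tau$ in $B_\rho(x)$ whenever $B_{2\rho}(x) \subset U_j$.

By Lemma \ref{le:comp} i), $G^\tau_t$ is $\sqrt t\,e^{-a/2t}$-close to $E^j_t$ in $B_{\rho/2}(x)$ for small $t \geq \tau$. By Lemma \ref{le:pers}, it is then a $\Lambda'$-regular flow on $[\tau,T]$, where $\Lambda'$ and $T$ are independent of $\tau$.
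Now $F_\tau(Y)$ lies within an exponentially small distance of $G^\tau_\tau$, while the loss in Lemma \ref{le:comp} ii) is only a power of $\tau$. Hence $F_t(Y) \subset \liminf_{\tau \to 0} G^\tau_t$. On the other hand
$G^\tau_\tau \subset N_{C\sqrt\tau}Y$, so $\limsup_{\tau\to0} G^\tau_t \subset F_t(Y)$. Therefore $F_t(Y)$ is a limit of $\Lambda'$-regular flows.
\end{proof}

\begin{corollary}\label{co:uniq}
Suppose that both $Y$ and $Y^*$ satisfy the hypothesis of Proposition \ref{pr:glue}, and that $F_t(Y)$ agrees with $F_t(Y^*)^*$ to exponential order at each point of $\del Y$. Then these two flows are equal for small $t$.
\end{corollary}
\begin{proof}
By (c) the first contains the second. By compactness and (a), at time $t_0$ the first lies within an exponentially small distance of the second. Apply Lemma \ref{le:comp} ii) and let $t_0 \to 0$.
\end{proof}

\section{Self-similar solutions from polyhedral cones}
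If $\calC$ is a closed cone, then $F_t(\calC) = \sqrt t\,E$, where $E = F_1(\calC)$. A family of hypersurfaces $\sqrt t\,\Sigma$ moves by mean curvature precisely when the mean curvature vector of $\Sigma$ is $x^\perp/2$,
that is, when $\Sigma$ is critical for the $g$-area
\[
\int_\Sigma e^{|x|^2/4}.
\]
Such a $\Sigma$ has no compact components, since $\Delta_\Sigma |x|^2 = 2n + |x^\perp|^2 > 0$. We need the following result of Ilmanen \cite{I2} and Chodosh, Choi, Mantoulidis and Schulze \cite[Theorem 8.21]{CCMS}, in the form given in \cite[Theorem 2.4]{CDS}.
\begin{quote}
If $2 \leq n \leq 6$ and $\calC \subset \RR^{n+1}$ is the cone over a smooth closed domain in the sphere, then $F_1(\calC)$ is bounded by a smooth $g$-minimal hypersurface, smoothly asymptotic to $\del\calC$. This hypersurface
minimizes $g$-area with respect to compactly supported enlargements of $F_1(\calC)$, and in particular is stable.
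\end{quote}
Let $\calC$ be a polyhedral cone, neither empty nor the whole space, and $2 \leq n \leq 6$. Choose a decreasing sequence of cones $\calC_j$ of the kind just described with intersection $\calC$.
By (b), the sets $E_j = F_1(\calC_j)$ decrease to $E$. Our first use of these is to show that the complement of $E$ has no thin parts.

\begin{lemma}\label{le:dens}
There is an $\e_0 = \e_0(n) > 0$ such that if $r \leq 1/(1+|x|)$ and $B_r(x) \setminus E$ has volume at most $\e_0r^{n+1}$, then $B_{r/2}(x) \subset E$.
\end{lemma}
\begin{proof}
Let $\mu(s)$ be the volume of $B_s(x) \setminus E_j$. The weight varies by a bounded factor on $B_r(x)$, so comparing $E_j$ with $E_j \cup \overline{B_s(x)}$ bounds the area of $\del E_j \cap B_s(x)$ by $C\mu'(s)$ for almost every $s \leq r$.
The isoperimetric inequality gives $\mu^{n/(n+1)} \leq C\mu'$. Since $\mu(r) \leq \e_0r^{n+1}$, this forces $\mu(r/2) = 0$ if $\e_0$ is small. Hence $B_{r/2}(x) \subset E_j$ for all $j$.
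\end{proof}

\begin{proposition}\label{pr:cone}
Let $\calC \subset \RR^{n+1}$ be a polyhedral cone, $1 \leq n \leq 6$, and $E = F_1(\calC)$. Then:
\begin{itemize}
\item[i)] $E$ is $r$-regular for some $r > 0$, and $\del E$ is $g$-minimal; it is stable if $n \geq 2$.
\item[ii)] $F_1(N_\delta\calC) \subset N_{\omega(\delta)}E$, where $\omega(\delta) \to 0$ as $\delta \to 0$.
\item[iii)] $\calC$ is tame. For any small $\eta > 0$ one may take $E^\tau_t = F_{t-\tau}(\sqrt\tau\,N_\eta E)$, and this flow is $\omega(\eta)\sqrt t$-close to $\sqrt t\,E$.
\end{itemize}
\end{proposition}
\begin{proof}
First note that i) and ii) imply iii). By scaling we may take $\tau = 1$. Translation invariance gives $N_\eta E \subset F_1(N_\eta\calC)$, so for $t \geq 1$,
\[
\sqrt t\,E \subset F_{t-1}(N_\eta E) \subset F_t(N_\eta\calC) = \sqrt t\,F_1(N_{\eta/\sqrt t}\,\calC) \subset \sqrt t\,N_{\omega(\eta)}E.
\]
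For small $\eta$, Lemma \ref{le:pers} shows that this is a regular flow. Moreover $F_1(N_\delta\calC) \subset N_\eta E$ once $\omega(\delta) \leq \eta$.

We prove i) and ii) by induction on $n$. When $n = 1$ the expanders are the geodesics of $g$, and these are described by Mazzeo and Saez \cite[\S 2]{MS}; see also \cite{EH1}. Two distinct directions at infinity are joined by a
geodesic $\gamma$ which is either a line through the origin or a polar graph over an interval of length less than $\pi$. In the second case the curvature $|x\cdot\nu|/2$ does not vanish, so $\gamma$ is convex and turns by less than $\pi$.
In both cases there is a unit vector $v$ with
\begin{equation}
\nu \cdot v \geq c > 0 \quad \mbox{along } \gamma.
\label{eq:graph}
\end{equation}
Thus $\gamma$ is an entire Lipschitz graph, and it has bounded curvature.

Write $\calC = \bigcap K_i$, where the complements of the $K_i$ are the open sectors making up the complement of $\calC$. Let $\gamma_i$ be the geodesic with the same ends as $\del K_i$, let $G_i$ be the region it bounds on the side
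of $K_i$, and let $v_i$ be as in (\ref{eq:graph}). Then $G_i \subset F_1(K_i)$ and $G_i^* \subset F_1(K_i^*)$. Since $K_i^* + \e v_i$ has positive distance from $K_i$ for each $\e > 0$, we get $F_1(K_i) = G_i$. By (c), $E = \bigcap G_i$, and the complements
of the $G_i$ are disjoint. The $\gamma_i$ have distinct ends, so they diverge at infinity and, being distinct geodesics, cannot touch. This gives i). Since $N_\delta K_i \subset K_i + C\delta v_i$, we have
$F_1(N_\delta\calC) \subset \bigcap N_{C\delta}G_i \subset N_{C\delta}E$, which is ii).

Now let $n \geq 2$. Near a unit vector $e$, $\calC$ coincides with a cone $\calC_e$ which is the product of $\RR e$ and a polyhedral cone in $e^\perp$ (possibly empty or all of $e^\perp$). By induction, $E_e = F_1(\calC_e)$ is regular and
satisfies ii), and so $\calC_e$ is tame. Apply Proposition \ref{pr:loc} at $e$ and rescale to $t = 1$. We obtain $a > 0$ such that
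\begin{equation}
E \mbox{ is $e^{-a|x|^2}$-close to $E_e$ in } B_1(x)
\label{eq:inf}
\end{equation}
whenever $|x|$ is large and $x/|x|$ is near $e$. Finitely many $e$ suffice to cover all directions.

Comparison with $E_j \cup \overline{B_R}$ bounds the areas of the stable hypersurfaces $\del E_j$ on compact sets. By the compactness theorem of Schoen and Simon \cite{SS}, since $n \leq 6$, a subsequence converges smoothly,
with finite multiplicities, to a smooth properly embedded $g$-minimal hypersurface. Because $E_j$ decreases to $E$, this limit is $\del E$ as a set. We must show that the multiplicity is one and control the geometry at infinity.

Let $x \in \del E$ with $|x|$ large, and put $r = |x|^{-2}$. By (\ref{eq:inf}), in $B_{2r}(x)$ the set $E$ contains one half-space and lies in the interior of another, $P$, whose boundary is parallel and at distance $o(r)$ as $|x| \to \infty$.
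The same is true of $E_j$ in $\overline{B_r(x)}$ for large $j$. The weight is constant on this ball up to a factor $1 + o(1)$. Comparing $E_j$ with $E_j \cup (P \cap \overline{B_r(x)})$, we see that $\del E_j \cap B_r(x)$ has area at most $1+o(1)$ times
that of a flat disc of radius $r$. The limit varifold has the same bound, and its mean curvature is at most $|x| = o(1/r)$. By Allard's theorem \cite{Al}, in a ball $B_{cr}(x)$ it is a single graph with multiplicity one and small gradient.
Elliptic estimates give $|\nabla^kA| \leq C_k|x|^{2k+2}$ there. These bounds are polynomial, whereas the error in (\ref{eq:inf}) is exponentially small. By interpolation, in the region where (\ref{eq:inf}) holds, $\del E$ is a normal graph over
$\del E_e$ of a function which tends to zero at infinity along with all its derivatives.

The multiplicity is constant on each component of $\del E$, and each component is unbounded. So it is one everywhere, and $E$ is a smooth domain with stable boundary. It is regular because the finitely many $E_e$ are. This proves i).

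If ii) fails, there are $\delta_j \to 0$ and $x_j \in F_1(N_{\delta_j}\calC)$ at distance at least $c > 0$ from $E$. By (b), $|x_j| \to \infty$, and we may assume that $x_j/|x_j| \to e$. For any $\delta > 0$, (e) shows that $x_j \in F_1(N_\delta\calC_e)$ for large $j$.
Since ii) holds for $\calC_e$, we get $\dist(x_j,E_e) \to 0$, and then $\dist(x_j,E) \to 0$ by (\ref{eq:inf}). This is a contradiction.
\end{proof}

We can now prove i)--iii) of the main theorem when $\Omega$ is a polyhedron. Near $p \in M$, the sets $\Omega$ and $\Omega^*$ coincide with the tame sets $p + \calC_p$ and $p + \calC_p^*$. Proposition \ref{pr:glue} gives smoothness and the curvature bound.
Convergence to $M$ follows from (a), since each point of $M$ is a limit of interior points both of $\Omega$ and of $\Omega^*$. Proposition \ref{pr:loc} gives ii), with an exponentially small error.

If some $\del\calC_p$ fattens, then $F_1(\calC_p) \cap F_1(\calC_p^*)$ has interior points, and by ii) so does $F_t(\Omega) \cap F_t(\Omega^*)$ for small $t$. If $\del\calC_p$ does not fatten, then the smooth domains $F_1(\calC_p)$ and $F_1(\calC_p^*)$ cover $\RR^{n+1}$ and have
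disjoint interiors, so $F_1(\calC_p) = F_1(\calC_p^*)^*$. When this holds for every $p$, Corollary \ref{co:uniq} gives $F_t(\Omega) = F_t(\Omega^*)^*$, which is the first alternative in iii).

\section{Curved polyhedra in three dimensions}
When the faces are curved, the errors are only polynomially small, and we must use stability. Let $\calC \subset \RR^3$ be a polyhedral cone, $E = F_1(\calC)$ and $\Sigma = \del E$. Fix $\alpha \in (0,1]$ and set
\[
m(x,t) = (|x|^2 + t)^{\alpha/2}, \qquad \calJ = \del_t - \Delta - |A|^2,
\]
where the time derivative is taken along the normal trajectories of the flow in question.

\begin{lemma}\label{le:W}
There is a smooth function $W$ on the flow $\sqrt t\,\Sigma$ such that
\[
C^{-1}\sqrt t\,m \leq W \leq C\sqrt t\,m, \qquad |\del_t^j\nabla^kW| \leq C_{jk}t^{-j-k/2}W, \qquad \calJ W \geq \frac{\alpha W}{4t}.
\]
\end{lemma}
\begin{proof}
We look for $W = t^{(1+\alpha)/2}w(x/\sqrt t)$. Then
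\[
\calJ W = t^{(\alpha-1)/2}\left(\frac\alpha2 - L\right)w, \qquad L = \Delta + \frac12 x\cdot\nabla + |A|^2 - \frac12,
\]
and $L$ is the stability operator of $\Sigma$. So we need $\calP w \geq 0$, where $\calP = \alpha/4 - L$.

Far out in a conical neighbourhood of a unit vector $e$, $\Sigma$ is $C^1$ close to the product of $\RR e$ with a union of planar geodesics. Assigning to each sheet the vector from (\ref{eq:graph}), we get a locally constant unit vector field $v_e$ on this part of $\Sigma$
with $\nu\cdot v_e \geq c > 0$. Using a finite partition of unity $\chi_e$ on the sphere, define for large $|x|$
\[
w_\infty = |x|^\alpha\sum \chi_e(x/|x|)\,\nu\cdot v_e,
\]
and extend this to a smooth positive function on $\Sigma$. Let $W_\infty$ be the corresponding function on the flow. Since $\calJ(\nu\cdot v) = 0$ for constant $v$, and $|\nabla\nu| \leq C/\sqrt t$,
\[
\calJ W_\infty = \left(\frac12 + O\Big(\frac{\sqrt t}{|x|}\Big)\right)\frac{W_\infty}{t}.
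\]
Hence $\calP w_\infty \geq 0$ outside a compact set. Choose a smooth compactly supported $\beta \geq 0$ with $\calP w_\infty + \beta \geq 0$.

As $\Sigma$ is stable and has no compact components, there is a positive solution $w_0$ of $Lw_0 = 0$, cf.\ \cite{FS}. Then $\calP w_0 > 0$, so $\calP$ satisfies the maximum principle on bounded domains. Solve $\calP z = \beta$ with zero boundary values on each domain of an
exhaustion of $\Sigma$. The solutions satisfy $0 \leq z \leq Cw_0$, with $C$ independent of the domain. In particular $z \leq C'w_\infty$ on the support of $\beta$, and then everywhere by the maximum principle. A subsequence converges to a solution $z$ on $\Sigma$ with
$0 \leq z \leq C'w_\infty$, and we take $w = w_\infty + z$. The derivative bounds are clear for $W_\infty$. For the other term they follow from interior parabolic estimates, since $t^{1/2+\alpha/4}z(x/\sqrt t)$ is annihilated by $\calJ$ when $|x|/\sqrt t$ is large.
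\end{proof}

We extend $W$ to a neighbourhood of $\sqrt t\,\Sigma$ of width $c\sqrt t$ by making it constant along normals. The bounds on its derivatives show that $\calJ W \geq \alpha W/8t$ on any flow which is sufficiently close to $\sqrt t\,\Sigma$ in $C^2$ at the scale $\sqrt t$.
We also recall the usual linearization. If the boundary of a regular flow, with the derivative bounds of \S 2, is displaced along its normal by a function $f$, then for the new family
\begin{equation}
Q = \calJ f + O(\e^2/\sqrt t)
\label{eq:lin}
\end{equation}
at each point where $|\del_t^j\nabla^kf| \leq \e\, t^{(1-k)/2-j}$ for $2j+k \leq 2$, provided $\e$ is small.

\begin{proposition}\label{pr:curved}
Let $\Omega \subset \RR^3$ be a curved polyhedron with $0 \in \del\Omega$ and tangent cone $\calC$ there. There is a closed set $X$, equal to $\Omega$ near $0$, such that $X$ and $X^*$ are tame and
\[
t^{-1/2}F_t(X) \to F_1(\calC), \qquad t^{-1/2}F_t(X^*) \to F_1(\calC^*) \qquad \mbox{as } t \to 0.
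\]
If $\del\calC$ does not fatten, then $F_t(X)$ agrees with $F_t(X^*)^*$ to exponential order at $0$.
\end{proposition}
\begin{proof}
Let $\rho$ be small; the constants $C, c$ below do not depend on it, and we always take $t \leq \rho^2$. Multiplying $\Phi - \mathrm{id}$ by a cutoff, we may assume that the chart $\Phi$ is unchanged in $B_\rho$, is the identity outside $B_{2\rho}$, and still satisfies $|D\Phi - I| \leq C|x|^\alpha$.
It is then a bi-Lipschitz homeomorphism of $\RR^3$. Put $X = \Phi(\calC)$. Let $\Phi_t$ be the convolution of $\Phi$ with a radial mollifier supported in $B_{\sqrt t}$. This is a diffeomorphism which is the identity outside $B_{3\rho}$, and
\begin{equation}
|\Phi_t - \Phi| \leq C\sqrt t\,m, \qquad |\del_t^jD^k(\Phi_t - \mathrm{id})| \leq C_{jk}\,m\,t^{(1-k)/2-j}, \quad j+k \geq 1.
\label{eq:Phi}
\end{equation}
Note that $m \leq C\rho^\alpha$ on $B_{30\rho}$, and that $m\circ\Phi_t$ is comparable to $m$. By (\ref{eq:Phi}), $\Phi_t$ carries a $\Lambda$-regular family with $|V| \leq C/\sqrt t$ to a $2\Lambda$-regular one when $\rho$ is small, and changes $Q$ by $O(m/\sqrt t)$.

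Let $E^\tau_t$ be the flows in Proposition \ref{pr:cone} iii). Their initial boundaries are parallel surfaces of $\sqrt\tau\,\Sigma$, so they satisfy the derivative bounds of \S 2 for all $t \geq \tau$, uniformly for small $\eta$. Hence we can fix $\eta$ so that $\calJ W \geq \alpha W/8t$ on $\del E^\tau_t$.
Let $\chi$ be a cutoff which equals $1$ on $B_{20\rho}$ and is supported in $B_{30\rho}$. Displace $\del E^\tau_t$ by $\pm K\chi W$, apply $\Phi_t$, and call the resulting domains $P^\pm_t$. By (\ref{eq:lin}), these satisfy
\[
\pm Q \geq (cK - CK^2\rho^\alpha - C)\,\frac{m}{\sqrt t} \geq 0 \qquad \mbox{in } B_{16\rho},
\]
if we fix $K$ large and then take $\rho$ small. They are regular families, with constants independent of $\rho$ and $\tau$.

Now let $G^\tau_t = F_{t-\tau}(\Phi_\tau(E^\tau_\tau))$, so that $P^-_\tau \subset G^\tau_\tau \subset P^+_\tau$. Apply Lemma \ref{le:comp} i) in $B_{8\rho}$, comparing $G^\tau_\tau$ with $P^+$ and $(G^\tau_\tau)^*$ with $(P^-)^*$. This controls $G^\tau_t$ in $B_{4\rho}$. If $|x| \geq 4\rho$, then $G^\tau_\tau = E^\tau_\tau$ in $B_\rho(x)$,
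and there we compare with $E^\tau_t$ itself. The exponential errors are less than $t^{(1+\alpha)/2}$ for $t \leq T(\rho)$, and we conclude that
\begin{equation}
G^\tau_t \mbox{ is $C\sqrt t\min(m,\rho^\alpha)$-close to } \Phi_t(E^\tau_t) \mbox{ in } \RR^3, \qquad \tau \leq t \leq T(\rho).
\label{eq:close}
\end{equation}
For small $\rho$, Lemma \ref{le:pers} shows that $G^\tau_t$ is a $\Lambda'$-regular flow, with $\Lambda'$ independent of $\rho$ and $\tau$.

Clearly $G^\tau_\tau \subset N_{C\sqrt\tau}X$. For the other inclusion in the definition of tameness, fix $\delta$ with $\omega(3\delta) \leq \eta/2$, and take $R$ from (e). Suppose that $y = \Phi(x)$ lies in $F_\tau(N_{\delta\sqrt\tau}X)$. The Lipschitz constant of $\Phi - \mathrm{id}$ is at most $C\rho^\alpha$, so for small $\rho$,
\[
N_{\delta\sqrt\tau}X \cap B_{R\sqrt\tau}(y) \subset (y - x) + N_{2\delta\sqrt\tau}\,\calC.
\]
By (e), $x \in F_\tau(N_{3\delta\sqrt\tau}\,\calC) \subset \sqrt\tau\,N_{\eta/2}E$. Also $|\Phi_\tau^{-1}(y) - x| \leq C\rho^\alpha\sqrt\tau \leq \eta\sqrt\tau/2$. Hence $\Phi_\tau^{-1}(y) \in E^\tau_\tau$, that is, $y \in G^\tau_\tau$. So $X$ is tame.

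Letting $\tau \to 0$ in (\ref{eq:close}), we find that $F_t(X)$ is $C\sqrt t\min(m,\rho^\alpha)$-close to $\Phi_t(\sqrt t\,E)$. This gives $t^{-1/2}F_t(X) \to E$. The same arguments apply to $\calC^*$ and $X^* = \Phi(\calC^*)$.

Suppose finally that $\del\calC$ does not fatten, so $F_1(\calC^*) = E^*$. Then the regular flow $I_t = F_t(X^*)^*$ is also $C\sqrt t\min(m,\rho^\alpha)$-close to $\Phi_t(\sqrt t\,E)$. In particular $d_{I_t} \leq C\sqrt t\,m$ on $F_t(X)$. Put $\widetilde W = W\circ\Phi_t^{-1}$.
At the scale $\sqrt t$, the maps $\Phi_t$ differ locally from a fixed translation by $O(\rho^\alpha)$, with all derivatives in space and time. Therefore $\calJ\widetilde W \geq \alpha\widetilde W/8t$ on $\del I_t$ if $\rho$ is small. For $t \geq \tau$, displace $\del I_t$ outward by
\[
f = K'(\tau/t)^{\alpha/16}\chi\widetilde W.
\]
We can choose $K'$, independently of $\rho$ and $\tau$, so that the new domain contains $F_\tau(X) \cap B_\rho$ at time $\tau$. Since $f \leq CK'\rho^\alpha\sqrt t$, the new family is uniformly regular for small $\rho$, and (\ref{eq:lin}) gives
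\[
Q \geq \frac{\alpha f}{16t} - \frac{Cf^2}{t^{3/2}} \geq 0 \qquad \mbox{in } B_{2\rho}.
\]
Apply Lemma \ref{le:comp} i) and let $\tau \to 0$. Then $f \to 0$ for each fixed $t$, so $d_{I_t} \leq \sqrt t\,e^{-a/2t}$ on $F_t(X) \cap B_{\rho/2}$. Since $I_t \subset F_t(X)$, this finishes the proof.
\end{proof}

Assertions i)--iii) of the main theorem for curved polyhedra now follow from Propositions \ref{pr:loc} and \ref{pr:glue} and Corollary \ref{co:uniq}, exactly as at the end of \S 3, with the sets $X$ in place of the tangent cones.

\section{Two examples}
It remains to prove the last two assertions of the main theorem. Both examples are built from the double cones
\[
\calD_a = \{y \in \RR^k : |y_k| \geq a(|y_1| + \cdots + |y_{k-1}|)\}, \qquad a > 0, \quad 3 \leq k \leq 6.
\]
Like the round double cones of \cite{ACI} and \cite{I2}, these have a critical aperture.

\begin{lemma}\label{le:crit}
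There is an $a_* \in (0,\infty)$ such that the origin is an interior point of $F_1(\calD_a)$ for $a \leq a_*$, and does not belong to $F_1(\calD_a)$ for $a > a_*$. For small $a$, the whole $y_k$-axis lies in the interior of $F_1(\calD_a)$.
\end{lemma}
\begin{proof}
As $a \to 0$, $\calD_a^*$ converges to a hyperplane. By (b) and (c), the volume of $B_R \setminus F_1(\calD_a)$ tends to zero for each $R$. Lemma \ref{le:dens} then shows that $F_1(\calD_a)$ contains any given ball when $a$ is small, and (a) takes care of the rest of the axis.
As $a \to \infty$, $\calD_a$ converges to a line, whose flow is empty for $t > 0$. So by (b) and monotonicity, the set of $a$ with $0 \in F_1(\calD_a)$ is an interval $(0,a_*]$. Finally, a smooth domain which is invariant under $y \mapsto -y$ cannot have the origin on its boundary.
\end{proof}

\begin{proposition}
For suitable small $a$ and $\e$, the boundary of
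\[
\Omega = \calC \cap [-1,1]^3, \qquad \calC = \calD_a \cup \{|y_2| \leq \e y_1\} \subset \RR^3,
\]
is an embedded polyhedral two-sphere which fattens. Thus it has two different smooth embedded evolutions.
\end{proposition}
\begin{proof}
The link of $\calC$ consists of two caps joined by a strip, so it is a disc. Hence $\Omega$ is the cone over a polygonal disc in the boundary of the cube, and $\del\Omega$ is an embedded sphere. We must show that $\del\calC$ fattens.

Fix $a$ as in the last sentence of Lemma \ref{le:crit}. For $t > 0$ the edge of the half-plane $\{y_2 = 0,\ y_1 \geq 0\}$ lies in the interior of $F_t(\calD_a)$, so the union of these two sets is a weak set flow. It starts in $\calC$. Therefore $x = (R,0,0)$ belongs to $F_1(\calC)$ for all $R > 0$ and all $\e$.

On the other hand, in a ball about $(1,0,0)$ whose radius is independent of $\e$, $\calC$ lies in the slab $|y_2| \leq 2\e$. Apply Lemma \ref{le:comp} i) to the static half-spaces $\pm y_2 \leq 3\e$, with $t_0$ very small and $t = R^{-2}$, and rescale. For large $R$ this gives
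\[
F_1(\calC) \cap B_1(x) \subset \{|y_2| \leq 3\e R + e^{-cR^2}\},
\]
with constants independent of $\e$. The complement of $F_1(\calC^*)$ lies in $F_1(\calC)$. So if we take $R$ large and then $\e$ small, Lemma \ref{le:dens}, with $r = 1/(1+R)$, shows that $x$ is an interior point of $F_1(\calC^*)$. As $F_1(\calC)$ is a smooth domain containing $x$, the set $F_1(\calC) \cap F_1(\calC^*)$ has interior points.
\end{proof}

Our last result shows that the singular times of a curved polyhedron can accumulate at $t = 0$. Such an accumulation was found by Miura \cite{Mi} for a mean convex hypersurface with one singular point. Here it is produced by an arbitrarily small smooth deformation of a polyhedron.

\begin{proposition}
For $3 \leq n \leq 6$ there are a compact polyhedron $P \subset \RR^{n+1}$ and diffeomorphisms $\Psi$ of $\RR^{n+1}$, arbitrarily close to the identity in $C^\infty_{\mathrm{loc}}$, such that $F_t(\Psi(P))$ is not a smooth family of smooth domains on any interval $(0,T)$.
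\end{proposition}
\begin{proof}
Use coordinates $(y,s) \in \RR^n \times \RR$, and let $P = (\calD_{a_*} \times \RR) \cap [-2,2]^{n+1}$. Choose a smooth function $a(s)$, as close as we wish to $a_*$, which is constant near each point $s = 1/j$, with $a(1/j) = a_*$ for even $j$ and $a(1/j) > a_*$ for odd $j$. Let $\Psi$ multiply $y_n$ by $a(s)/a_*$.

Near $(0,1/j)$ the set $\Psi(P)$ coincides with the tame set $\calD_{a(1/j)} \times \RR$. By Proposition \ref{pr:loc} and Lemma \ref{le:crit}, once $t$ is small enough, depending on $j$, this point lies inside $F_t(\Psi(P))$ if $j$ is even and outside if $j$ is odd. Hence the number of points at which $\del F_t(\Psi(P))$ meets the $s$-axis tends to infinity as $t \to 0$.

Suppose that the flow were smooth on $(0,T)$. It is compact and invariant under $(y,s) \mapsto (-y,s)$, so its boundary meets the axis orthogonally. The number of intersection points would then be finite and independent of $t$, which is a contradiction.
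\end{proof}

\end{document}
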